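\documentclass[11pt, oneside, reqno]{amsart}
\usepackage{geometry,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\jap}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}{Definition}
\numberwithin{equation}{section}

\title[Nonlinear quasinormal ringdown]{Nonlinear quasinormal ringdown of asymptotically flat black holes}
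\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study semilinear wave equations on subextremal Kerr black holes, for small analytic data without symmetry. The solutions have polynomial tails, which conceal the quasinormal modes and interact with them. We show that the Laplace transform of the exact solution nevertheless continues holomorphically into the left half-plane, away from horizontal cuts issuing from the finite sums of quasinormal frequencies. On Schwarzschild the continuation reaches every depth. It yields an expansion into a tail and modulated linear, quadratic and higher modes, to arbitrary exponential order and uniformly up to null infinity. On rotating Kerr the continuation holds in a strip extending beyond the high frequency spectral gap. Under a non-resonance condition each mode has a limiting amplitude, and these amplitudes satisfy the recursion of black hole perturbation theory exactly.
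\end{abstract}
\maketitle

\section{Introduction}

Let $g$ be a Kerr metric with $|a|<M$, and consider the equation
\begin{equation}\label{we}
\Box_g\phi=\sum_{p=2}^{p_0}F_p\,\phi^p,
\end{equation}
with coefficients independent of time. The right-hand side may be, for example, $\pm\phi^3$, or $\phi^2$ multiplied by the Kretschmann scalar. This is the simplest setting in which to ask whether a black hole still rings at its quasinormal frequencies when nonlinear effects are included.

We work on a hyperboloidal foliation. Let $(t,r,\theta,\varphi)$ be Boyer--Lindquist coordinates, let $\Delta=r^2-2Mr+a^2$ have largest root $r_+$, and put $\kappa^2=\min_{r>r_+}(r^2+a^2)^2/\Delta$. The minimum is unique and non-degenerate, so we may define $h(r)$ by
\[
(\Delta h')^2=(r^2+a^2)^2-\kappa^2\Delta ,
\]
with $\Delta h'$ analytic and positive for large $r$. Set
\[
\tau=t-h(r),\qquad x=\frac1r,\qquad \varphi_*=\varphi+\int\frac{a\,dr}{\Delta},\qquad \psi=r\phi .
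\]
Fix $r_0$ slightly less than $r_+$ and let $\Sigma=[0,r_0^{-1}]_x\times S^2$. Then \eqref{we} becomes
\begin{equation}\label{we2}
P\psi=\cN(\psi):=\sum_{p=2}^{p_0}N_p\psi^p,\qquad P=r(r^2+a^2\cos^2\theta)\,\Box_g\,r^{-1}.
\end{equation}
The operator $P$ has analytic coefficients on $\R\times\Sigma$, including at null infinity $x=0$. The coefficient of $\p_\tau^2$ is $a^2\sin^2\theta-\kappa^2<0$. We assume that the $F_p$ are analytic on $\Sigma$ and that $F_2$ vanishes at $x=0$, so that the $N_p$ are analytic. We fix analytic functions $\psi^0,\psi^1$ on $\Sigma$ and prescribe
\begin{equation}\label{data}
(\psi,\p_\tau\psi)|_{\tau=0}=\epsilon\,(\psi^0,\psi^1).
\end{equation}

\subsection{The linear problem}
Let $P(s)=e^{-s\tau}Pe^{s\tau}$. Near $x=0$ this is modelled on $\p_xx^2\p_x+2s\p_x-\ell(\ell+1)$, the operator studied by Gajic and Warnick \cite{GW1}. Smoothness at $x=0$ fails to exclude the ingoing solution $e^{2s/x}$, and they showed that Gevrey regularity does exclude it for $s$ in a sector. Quasinormal frequencies then become eigenvalues, with no cut-off near infinity. Their construction was carried over to Kerr in \cite{GW2}, and Galkowski and Zworski \cite{GZ} related it to holomorphy in a sector of complex $r$.

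We use the definition by complex scaling, due to S\'a Barreto and Zworski \cite{SZ} for $a=0$ and to Stucker \cite{St} in general. For $s\notin\R$, rotate $r$, outside a large compact set, onto a ray where $\Re(sr)>0$. The Laplace transform of $\Box_g$ is then Fredholm on Sobolev spaces, and $s$ is a \emph{quasinormal frequency} if it is not invertible. We call $s$ \emph{simple} if the inverse has a simple pole there. Let $\cQ$ be the set of non-real quasinormal frequencies. It is symmetric about the real axis and has no finite accumulation point \cite[Theorems 1.1, 1.6]{St}. It lies in $\{\Re s<0\}$ by mode stability \cite{Wh,SR}. Let $\nu>0$ be the minimal expansion rate of the null geodesic flow normal to the trapped set, measured in the time $t$. For $\gamma<\nu/2$, only finitely many points of $\cQ$ have $\Re s\ge-\gamma$ \cite{St,Dy2}. In particular,
\[
\gamma_1:=\min\Big\{\frac\nu2,\ \inf_{s\in\cQ}|\Re s|\Big\}>0 .
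\]

With a positive cosmological constant, waves decay exponentially and the modes appear directly in their late time asymptotics. See \cite{BH,Va} for linear equations and \cite{HV1} for semilinear ones. On Kerr the late time behaviour is instead a polynomial tail \cite{Hi}. For a linear wave one can separate poles from the branch cut, as proposed by Leaver \cite{Le}. Dyatlov \cite{Dy1} also proved that linear waves of high frequency ring for a logarithmically long time.

For \eqref{we} superposition is lost, and the tail acts on each mode as a slowly decaying potential. The known asymptotic results \cite{To,LX} have polynomial remainders, which are larger than any mode. Modes at sums of quasinormal frequencies are found in formal perturbation theory \cite{OIS,LH} and in simulations \cite{Ch,Mi}, and their coupling to the tail has been organised order by order in \cite{Su}. We know of no theorem which identifies quasinormal modes in the exact solution of a nonlinear equation on an asymptotically flat black hole.

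\subsection{The nonlinear problem}
For a finite multiset $\bs$ of elements of $\cQ$, let $\lambda_\bs$ be its sum, with $\lambda_\emptyset=0$. Let $\Lambda$ be the set of these sums, and put
\[
\cS=\overline{\Lambda+(-\infty,0]},\qquad
\gamma_\infty=\begin{cases}\infty,&a=0,\\ \nu/2,&a\neq0,\end{cases}\qquad b_*=\gamma_\infty+\gamma_1 .
\]
The results below hold in the supremum norm on $\Sigma$, so they apply on the horizon and to the radiation field at $x=0$.

\begin{Theorem}\label{Thm1}
There is $\epsilon_0>0$ such that for $|\epsilon|<\epsilon_0$ the solution of \eqref{we2}, \eqref{data} is global and bounded, and
\[
\hat\psi(s)=\int_0^\infty e^{-s\tau}\psi(\tau)\,d\tau
\]
extends holomorphically from $\{\Re s>0\}$ to $\{\Re s>-b_*\}\setminus\cS$.
\end{Theorem}

The excluded set is thin. For $a\ne0$ it is a locally finite union of half-lines in $\{\Re s>-b_*\}$. For $a=0$ its intersection with any vertical strip lies in a closed countable union of horizontal lines. In the time domain we obtain the following, with the same $\epsilon_0$.

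\begin{Theorem}\label{Thm2}
Let $b<\gamma_\infty$, so that $b$ is arbitrary if $a=0$. Let $\eta>0$ and $\vartheta<\pi/2$. There are a locally finite set $\{\lambda_j\}\subset\Lambda$, with $\lambda_0=0$, and functions $A_j$ holomorphic in $|\arg\tau|<\vartheta$, such that
\[
\psi(\tau)=\sum_je^{\lambda_j\tau}A_j(\tau)+O(e^{-b\tau})\qquad\text{as }\tau\to+\infty .
\]
In the sector, $A_0=O(|\tau|^{-1/2})$ and $\sum_j\sup e^{-\eta|\tau|}|A_j|<\infty$.
\end{Theorem}

The growth condition prevents the $A_j$ from oscillating, since $e^{\zeta\tau}$ satisfies it only for $\zeta$ near a thin sector about the negative real axis. Thus $A_0$ is the tail, and the other terms are modulated modes. Our last theorem shows that the modulation settles down. Write $\Pi_\delta(\lambda)=\{\Re z>\Re\lambda-\delta,\ |\Im(z-\lambda)|<\delta\}$.

\begin{Definition}
A multiset $\bs$ is \emph{non-resonant} if, for some $\delta>0$, it is the only multiset whose sum lies in $\Pi_\delta(\lambda_\bs)$.
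\end{Definition}

Every sub-multiset of $\bs$ is then non-resonant with the same $\delta$, as one sees by adding its complement. A single frequency with $\Re s>-2\gamma_1$ is non-resonant unless another lies directly to its right.

\begin{Theorem}\label{Thm3}
Let $\bs\ne\emptyset$ be a non-resonant multiset of simple quasinormal frequencies with $\Re\lambda_\bs>-b_*$. Then
\[
a_\bs=\lim_{z\to0}z\,\hat\psi(\lambda_\bs+z)
\]
exists, uniformly in closed subsectors of $|\arg z|<\pi$, and
\begin{equation}\label{rec}
P(\lambda_\bs)a_\bs=\sum_pN_p\sum_{\bt_1+\dots+\bt_p=\bs}a_{\bt_1}\cdots a_{\bt_p},
\end{equation}
where the inner sum is over ordered decompositions into non-empty multisets. The amplitude $a_\bs$ is outgoing and depends analytically on $\epsilon$. If $\bs=\{s\}$, it is a quasinormal mode or zero, and equals $\epsilon a^{\mathrm{lin}}+O(\epsilon^2)$, where $a^{\mathrm{lin}}$ is the residue for the linear solution with data $(\psi^0,\psi^1)$. If $\Re\lambda_\bs>-b$, the expansion of Theorem \ref{Thm2} can be chosen with $\lambda_j=\lambda_\bs$ and $A_j(\tau)\to a_\bs$ for some $j$.
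\end{Theorem}

For instance, on Schwarzschild a non-resonant pair $\{s,s\}$ has amplitude exactly $P(2s)^{-1}(N_2a_{\{s\}}^2)$. The tail and all higher orders in $\epsilon$ enter only through $a_{\{s\}}$. Corollary \ref{moments} gives a formula recovering frequencies and amplitudes from the nonlinear signal.

The results have three limitations. They concern a semilinear scalar equation, not the Einstein equations. They require analytic data. Finally, for $a\neq0$ we stop at depth $b_*$, beyond which products of high frequency modes, or of high and low frequency modes, would have to be analysed. This strip contains sums of two or more frequencies only if $\gamma_1<\nu/2$.

The nonlinear source is not compactly supported, so we follow \cite{GW1} in building the outgoing condition into a space of functions defined up to null infinity. This space must now be an algebra. A single complex scaling does not suffice, because positive and negative frequencies are scaled in opposite directions and the nonlinearity mixes them. We therefore use functions holomorphic in the region between the two contours. The main linear result, Proposition \ref{mainprop}, bounds the resolvent on both contours, including the one scaled in the wrong direction. It needs no loss of derivatives once time is shifted into the complex domain by an amount depending on position. The Laplace transform of \eqref{we2} is then a convolution equation, which we solve in regions bounded by the graph of a subadditive function.

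The creation of singularities at sums of singularities is familiar from \'Ecalle's theory of resurgence for nonlinear ordinary differential equations; see \cite{Co}. To pass all the overtones of Schwarzschild we commute with the vector field of Holzegel and Kauffman \cite{HK}, which is tangent to our foliation. The gain in damping from such commutations is the mechanism of \cite[Theorem 2]{Dy2}.

\section{The function spaces}

Throughout, $s=\sigma+i\omega$. Fix a large $R$, depending only on $M$ and $a$. From now on we cut off the integral defining $\varphi_*$, so that $\varphi_*=\varphi$ for $r\ge R/2$.

For small $\alpha_0>0$ choose a smooth non-decreasing function $\alpha(y)$ as follows. On $y\le1/\alpha_0$ it is $\alpha_0$ times a fixed function, which vanishes precisely for $y\le R$ and equals $1$ for $y\ge2R$. For $y\ge2R$ it satisfies $y\alpha'\le\alpha/2$, and for large $y$ it equals $\pi/2$. Define
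\[
\cC_\pm=\{r=ye^{\pm i\alpha(y)}:\ y\ge r_0\}.
\]
In the $x$-plane, the parts with $y\ge R$ bound a Jordan domain $D$. It agrees with $\{\Re x>0\}$ near $x=0$, and $|\Im x|=O(\alpha_0)$ on it.

Define $H$ for $|r|\ge R/2$ by $(\Delta H')^2=(r^2+a^2)^2+M^2\Delta$, with $H-h\to0$ at infinity. Then $H-h$ is analytic at $x=0$. Let $0\le\chi_1(y)\le1$ vanish for $y\le3R$ and equal $1$ for $y\ge4R$. On each contour put
\[
q=\Im h-\tilde q,\qquad \frac{d\tilde q}{dy}=\chi_1\frac{d\Im H}{dy},\qquad \tilde q=\Im H\ \text{ for }y\ge4R .
\]
Then $q=O(\alpha_0)$. On the real part of $\cC_\pm$ we have $q=\mp c$, for a constant $c>0$.

Let $V=x\p_x$, acting along the contours, and let $\Omega$ denote the rotation vector fields. Fix an integer $J\ge0$, which is suppressed in the notation and is zero unless $a=0$. For a function on the disjoint union of the sets $\cC_\pm\times S^2$, set
\[
\|u\|_{k,\omega}=\sum_\pm\sum_{j\le J}\sum_{i+|l|\le k}\jap\omega^{k-i-|l|}\big\|e^{\omega q}V^{i+j}\Omega^lu\big\|_{L^2(\cC_\pm\times S^2,\,|dx|)} .
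\]
Define $|u|_{k,\omega}$ in the same way, using the supremum over the blocks $2^{-n-1}\le r_0|x|\le2^{-n}$ of the $L^2(|dx/x|)$ norms. We omit $\omega$ when it is zero. Let $k\ge4$.

We call $u$ \emph{admissible} if its values on the two copies of $[r_0,R]$ agree, and $xu$ extends to a continuous $L^2(S^2)$-valued function on $\overline D$ which is holomorphic in $D$. Let $Y^k$ and $E^k$ be the spaces of admissible functions with $\|u\|_k<\infty$ and $|u|_k<\infty$ respectively. Note that $E^k\subset x^\beta Y^k$ for $\beta<1/2$.

By the Phragm\'en--Lindel\"of principle, elements of $E^k$ are bounded on $D$, and elements of $Y^k$ are $O(|x|^{-1/2})$. The extension property is equivalent to the vanishing of $\oint_{\p D}x^{n+1}u\,dx$ for all $n\ge0$ \cite[Chapter II]{Wa}, so it is preserved by differentiation. Hence an element of $E^k$ determines, and is determined by, a function on the real slice $\Sigma$. That function has $k-2$ bounded derivatives with respect to $V$ and $\Omega$.

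Let $\chi_\infty(y)$ vanish for $y\le3R/2$ and equal $1$ for $y\ge2R$, and put
\[
[u]_s=\|u\|_{k+1,\omega}+\|\chi_\infty u\|_{k+2,\omega}+\min(1,|s|)\,\|\p_xu\|_{k,\omega}.
\]
Let $X^k$ consist of the admissible $u$ with $[u]_1+\|P(0)u\|_k<\infty$. Define $X^k_0$ in the same way, omitting the term in $\p_xu$. Then $P(s):X^k\to Y^k$ is a polynomial in $s$.

\begin{Lemma}\label{prod}
Uniformly in $\omega,\omega'$ and $s\neq0$,
\begin{gather}
|uv|_{k,\omega+\omega'}\lesssim|u|_{k,\omega}|v|_{k,\omega'},\qquad \|uv\|_k\lesssim|u|_k\|v\|_k,\label{alg}\\
|u|_{k+1,\omega}\lesssim(1+|s|^{-1/2})[u]_s\quad\text{for }u\in X^k.\label{emb}
\end{gather}
\end{Lemma}
\begin{proof}
Suppose $|\omega|\ge|\omega'|$ and write $\p$ for $V$ or $\Omega$. Leibniz's rule gives products of $\jap\omega^{k-i-i'}e^{\omega q}\p^iV^ju$ and $e^{\omega'q}\p^{i'}V^{j'}v$, with $i+i'\le k$ and $j+j'\le J$. On each block these factors are bounded in $H^{i'}$ and $H^{k-i'}$, so their product is bounded in $L^2$. This proves \eqref{alg}.

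For \eqref{emb} we need only work near $x=0$. Let $A=\|\chi_\infty u\|_{k+2,\omega}$ and $B=\|\p_xu\|_{k,\omega}$. On the $n$th block, a term with $i\ge1$ is bounded by $\min(2^{n/2}A,2^{-n/2}B)\le\sqrt{AB}$. For $i=0$ put $T=(\jap\omega^2-\Delta_{S^2})^{1/2}$ and $v=\chi_\infty e^{\omega q}V^ju$. Then
\[
\sup_x\|T^{k+1}v\|^2_{L^2(S^2)}\le2\|T^{k+2}v\|_{L^2}\|T^k\p_xv\|_{L^2}\lesssim A(A+B+\|u\|_{k+1,\omega}).\qedhere
\]
\end{proof}

The following is our main linear result. It is proved in Section \ref{sec:lin}.

\begin{Proposition}\label{mainprop}
Fix $b,\delta>0$ and $0<\gamma<\gamma_\infty$. Take $J=0$ if $\gamma<\nu/2$, and $J$ sufficiently large otherwise. For all sufficiently large $k$, the operator $P(s):X^k\to Y^k$ has an inverse $R(s)$ which is meromorphic for $|\sigma|\le b$, $\omega\ne0$. Its poles lie in $\cQ$, and have order at most one at simple frequencies. Let $\Upsilon$ be the set of $s\ne0$ with
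\[
|\sigma|\le b,\qquad|\omega|\ge\delta|s|,\qquad\operatorname{dist}(s,\cQ)\ge\delta,\qquad|\sigma|\le\gamma\ \text{ if }|\omega|\ge1/\delta .
\]
There are $\beta\in(0,\frac12)$ and a bounded operator $R(0)$ on $Y^k$ such that, on $\Upsilon$,
\begin{align}
|R(s)f|_{k+1,\omega}&\lesssim(|s|^{-1/2}+|s|)\|f\|_{k,\omega},&\|R(s)f\|_{k,\omega}&\lesssim\|f\|_{k,\omega},\label{R1}\\
|R(s)f|_{k+1,\omega}&\lesssim(|s|^{\beta-1/2}+|s|)|f|_{k,\omega},&\|\p_xR(s)f\|_{k,\omega}&\lesssim(|s|^{\beta-1}+|s|)|f|_{k,\omega},\label{R2}
\end{align}
and, if also $|s|\le1$,
\begin{equation}\label{R3}
\|R(s)f-R(0)f\|_k\lesssim|s|^\beta|f|_k .
\end{equation}
\end{Proposition}

\subsection{Algebras of Laplace transforms}
Let $d:\R\to[0,\infty)$ be even, bounded, Lipschitz and subadditive, and vanish only at $0$. Put
\[
\cO_d=\{|\sigma|<d(\omega)\},\qquad\mu_c(\omega)=|\omega|^{-c}\jap\omega^{c-2}.
\]
For $\rho>\sup|q|$, let $\cA^\rho_d$ be the Banach space of holomorphic $\hat u:\cO_d\to E^k$ with
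\[
|\hat u(s)|_{k,\omega}\le Ce^{-\rho|\omega|}\mu_{1/2}(\omega),
\]
normed by the least $C$. Define $\cB_d^\rho\subset\cA_d^\rho$ in the same way with $\mu_{\beta/2}$. We write $\cA_0^\rho,\cB_0^\rho$ for the corresponding spaces of measurable functions on the imaginary axis.

We identify $\hat u$ with $u(\tau)=\frac1{2\pi}\int e^{i\omega\tau}\hat u(i\omega)\,d\omega$. This function is bounded and continuous for $|\Im\tau+q(x)|\le\rho$, and holomorphic in $\tau$ in the interior. It tends to zero as $\Re\tau\to\pm\infty$.

\begin{Lemma}\label{conv}
Multiplication is bounded $\cA_d^\rho\times\cA_d^\rho\to\cB_d^\rho$. If $\cO_d\subset\Upsilon$, then $R(s)$ defines a bounded map $\mathcal R:\cB_d^\rho\to\cA_d^\rho$. Both statements also hold for $d=0$.
\end{Lemma}
\begin{proof}
For $s=-td(\omega)+i\omega$ with $|t|<1$, define
\[
\widehat{uv}(s)=\frac1{2\pi i}\int\hat u(\zeta)\hat v(s-\zeta)\,d\zeta\quad\text{along}\quad\zeta=-td(\omega')+i\omega',\ \ \omega'\in\R .
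\]
Since $d$ is even and subadditive, $|\Re(s-\zeta)|\le|t|\,d(\omega-\omega')$. So both arguments lie in $\cO_d$, except at $\zeta=0$ and $\zeta=s$. The bound follows from \eqref{alg} and $\mu_{1/2}*\mu_{1/2}\lesssim\mu_{\beta/2}$.

The set of permitted $\zeta$ has convex horizontal sections, and the two singularities are integrable. By Cauchy's theorem, we may therefore modify the contour on a compact set to any other permitted Lipschitz graph through $0$ and $s$. For $s'$ near $s$, displace it by $(s'-s)\chi(\omega')$, where the cut-off $\chi$ is $0$ near $\omega'=0$ and $1$ near $\omega'=\omega$. The resulting integral is holomorphic in $s'$. It equals $\widehat{uv}(s')$, since the integrand decays at infinity.

The bound for $\mathcal R$ follows from \eqref{R2} and $|\cdot|_{k,\omega}\le\jap\omega^{-1}|\cdot|_{k+1,\omega}$.
\end{proof}

\section{The time dependent problem}

On the real slice let $\cE[u](\tau)$ be the sum of the $L^2(\Sigma)$ norms of $u$, $Vu$, $\Omega u$ and $\p_\tau u$. By Hardy's inequality, its square is equivalent to the non-degenerate energy of $u/r$. This energy is uniformly bounded for linear waves \cite[Theorem 3.1, \S3.3]{DRS}, and the red-shift estimate extends the bound to $r\ge r_0$. Duhamel's principle gives
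\begin{equation}\label{energy}
\cE[u](\tau)\le C\int_{-\infty}^\tau\|Pu\|_{L^2(\Sigma)}\,d\tau'\qquad\text{if }\cE[u]\to0\text{ as }\tau\to-\infty .
\end{equation}
We use this only to identify solutions constructed in the frequency domain. We say that a function has \emph{Gaussian decay} if it is $O(e^{-c(\Re\tau)^2})$ for some $c>0$. Put $\rho=2\sup|q|$.

\begin{Theorem}\label{global}
If $\alpha_0$ is small, there is $\epsilon_0>0$ such that for $|\epsilon|<\epsilon_0$ the solution $\psi$ is global. There is also a function $\Psi$, holomorphic in $\epsilon$ and in $|\Im\tau|\le2\rho$ with values in every $E^k$, such that:
\begin{enumerate}
\item On the real axis $\Psi-1_{\tau\geq0}\psi$ has Gaussian decay. In the strip, $\Psi$ has Gaussian decay as $\Re\tau\to-\infty$, and $f_0:=P\Psi-\cN(\Psi)$ has Gaussian decay in both directions, in every $E^k$.
\item For every $k$, $\Psi\in\cA_0^\rho$, and $|\Psi|_k+|\p_\tau\Psi|_k+\|\p_x\Psi\|_k\to0$ as $\Re\tau\to\infty$ in the strip, locally uniformly in $\epsilon$.
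\end{enumerate}
\end{Theorem}
\begin{proof}
Since $k$ is arbitrary we may take $J=0$. By the Cauchy--Kovalevskaya theorem with parameter, $\psi$ is holomorphic and bounded for small $\epsilon$ on a set $U=\{|\tau|<2\delta_0\}\times\mathcal V$, where $\mathcal V$ is a complex neighbourhood of $\Sigma$. Write $\psi=\sum_{n\ge1}\epsilon^n\psi_n$, so that $\sup_U|\psi_n|\le C_1^n$. Choose $\alpha_0$ so small that $\overline D\times S^2\Subset\mathcal V$ and $4\rho<\delta_0$.

We first construct a holomorphic substitute for a cut-off in time. Let $\chi_0(\Re\tau)$ be $0$ for $\Re\tau\le0$ and $1$ for $\Re\tau\ge\delta_0$. Set
\[
Gu(\tau)=\frac1\pi\int_{|\Im\tau'|<\delta_0}\frac{e^{-(\tau-\tau')^2}}{\tau-\tau'}\,u(\tau')\,\bar\p\chi_0(\tau')\,dA(\tau'),\qquad Zu=\chi_0u-Gu .
\]
Then $\bar\p Zu=0$. For $|\Im\tau|\le4\rho$, both $Gu$ and the holomorphic function $[P,Z]u$ have Gaussian decay with all derivatives. They depend only on $u|_U$ and are controlled by $\sup_U|u|$.

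Let $\mathcal W$ consist of the bounded holomorphic functions on $U$ which extend to $\Re\tau\ge0$ in such a way that $Zu\in\cA_0^{3\rho}$. Give it the sum of the two norms. We claim that
\begin{equation}\label{Zprod}
\|Z(uv)\|_{\cB_0^{3\rho}}\lesssim\|u\|_{\mathcal W}\|v\|_{\mathcal W}.
\end{equation}
Indeed,
\[
Z(uv)=(Zu+Gu)(Zv+Gv)+(\chi_0-\chi_0^2)uv-G(uv).
\]
Restrict this to the lines $\tau=t-iq(x)\mp3i\rho$, $t\in\R$. For a holomorphic function, this multiplies the Fourier transform by $e^{\omega q\pm3\rho\omega}$. Apart from $Zu$ and $Zv$, the terms on the right are Schwartz functions of $t$. The convolution estimate of Lemma \ref{conv} therefore applies on each line, and the two bounds together give \eqref{Zprod}.

Each $\psi_n$ is a global real-time solution of $P\psi_n=g_n$, where $g_n$ is the coefficient of $\epsilon^n$ in $\cN(\psi)$. Suppose that $\psi_1,\dots,\psi_{n-1}\in\mathcal W$. Then $Z\psi_n$ and $\mathcal R(Zg_n+[P,Z]\psi_n)$ solve the same equation on $\R\times\Sigma$, and so agree by \eqref{energy}. Hence $\psi_n\in\mathcal W$. By \eqref{Zprod}, the series $\sum\epsilon^n\|\psi_n\|_{\mathcal W}$ is majorised by the solution of
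\[
m=\frac{CC_1\epsilon}{1-C_1\epsilon}+C\sum_{p=2}^{p_0}m^p,\qquad m|_{\epsilon=0}=0 .
\]
This is analytic near $\epsilon=0$. Doing this for one fixed $k$ determines $\epsilon_0$.

Put $\Psi=Z\psi=\mathcal R(Z\cN(\psi)+[P,Z]\psi)$. By \eqref{R2}, $\mathcal R$ gains a derivative at the cost of a power of $\omega$, which is absorbed by decreasing $3\rho$ slightly. Iterating with \eqref{Zprod} gives $\Psi\in\mathcal R(\cB_0^{\rho'})$ for every $k$ and every $\rho'<3\rho$, with no further restriction on $\epsilon$. Now (1) follows from $\Psi=\chi_0\psi-G\psi$. Part (2) follows from \eqref{R2} and the Riemann--Lebesgue lemma, since $|\omega|^{\beta/2-1}$ is locally integrable.
\end{proof}

\subsection{Continuation to the left half-plane}
Fix $b<b_*$ and a large number $L$. If $a=0$, put $\gamma=b$ and $\Lambda'=\Lambda$. If $a\ne0$, choose $\gamma<\nu/2$ with $b<\gamma+\min(\gamma,\gamma_1)$, and let $\Lambda'$ be the additive semigroup generated by $\Lambda$ and the points $-\gamma+i\omega$ with $|\omega|\ge L$.

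In the second case, a generator with real part at most $-\gamma$ can occur in a sum with real part at least $-b$ only on its own. This shows that $\Lambda$ is locally finite in $\{\Re s>-b_*\}$. It also shows that the new generators contribute no point with $\Re\lambda\ge-b$ and $|\Im\lambda|<L$.

Define
\begin{equation}\label{depth}
d(\omega)=\min\Big\{b,\ \inf_{\lambda\in\Lambda'}\big((1-L^{-1})|\Re\lambda|+L|\omega-\Im\lambda|\big)\Big\}.
\end{equation}
This function is even and Lipschitz, and it is subadditive because $\Lambda'$ is a semigroup. It equals $L|\omega|$ near $0$ and is bounded below away from $0$. For $s\in\cQ$ we have $d(\Im s)\le|\Re s|-\gamma_1/L$. Hence $\cO_d\subset\Upsilon$ for some $\delta>0$. Choose $J$ and $k$ as in Proposition \ref{mainprop}.

\begin{Theorem}\label{cont}
For $|\epsilon|<\epsilon_0$ we have $\Psi\in\cA_d^\rho$, with norm locally bounded in $\epsilon$.
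\end{Theorem}
\begin{proof}
The constants of Lemma \ref{conv} depend on $d$, so we obtain smallness by starting at a late time. Let $\chi(\tau)=\pi^{-1/2}\int_{-\infty}^\tau e^{-t^2}dt$, $\Psi_T=\Psi(\cdot+T)$ and $u=\chi\Psi_T$. Then $Pu=\cN(u)+f$, where
\[
f=[P,\chi]\Psi_T+\sum_pN_p(\chi-\chi^p)\Psi_T^p+\chi f_0(\cdot+T).
\]
By Theorem \ref{global}, $\|f(\tau)\|_k\le o(1)e^{-c(\Re\tau)^2}$ in $|\Im\tau|\le2\rho$ as $T\to\infty$. Shifting the contour in the Laplace integral gives $\|\hat f(s)\|_k\le o(1)e^{-2\rho|\omega|}$ for $|\sigma|\le b$. By \eqref{R1}, $\mathcal Rf\to0$ in $\cA_d^\rho$. For large $T$, Lemma \ref{conv} therefore shows that the iteration
\[
u_0=0,\qquad u_{n+1}=\mathcal R(f+\cN(u_n))
\]
converges in $\cA_d^\rho$.

The $u_n$ are uniformly bounded on $\R\times\Sigma$. So \eqref{energy} gives
\[
\cE[u-u_{n+1}](\tau)\le C\int_{-\infty}^\tau\cE[u-u_n]\,d\tau'.
\]
Since $\cE[u]\lesssim e^{2C\tau}$, we find $\cE[u-u_n]\lesssim2^{-n}e^{2C\tau}$. The limit of the iteration is thus $u$. Finally, $(1-\chi)\Psi_T$ has Gaussian decay in the strip, so it also lies in $\cA_d^\rho$.
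\end{proof}

Increasing $b$ and $L$ replaces $d$ by a function which is at least $(1+c)d$, for some $c>0$. The bounds of Theorem \ref{cont} therefore hold on the contour $\Gamma=\{-d(\omega)+i\omega\}$ itself, and
\begin{equation}\label{brom}
\Psi(\tau)=\frac1{2\pi i}\int_\Gamma e^{\zeta\tau}\hat\Psi(\zeta)\,d\zeta\qquad\text{for }\tau\ge0 .
\end{equation}
Let $\cL$ denote the Laplace transform over $\tau\ge0$. By Theorem \ref{global}, the functions $\hat\psi$, $\hat\Psi$ and $\cL\Psi$ differ by entire functions.

\begin{proof}[Proof of Theorem \ref{Thm1}]
By \eqref{brom}, $\cL\Psi(s)=\frac1{2\pi i}\int_\Gamma\hat\Psi(\zeta)(s-\zeta)^{-1}d\zeta$ is holomorphic to the right of $\Gamma$. Suppose $s\notin\cS$ and $\Re s>-b$. Then some $\Pi_\delta(s)$ contains no point of $\Lambda$, and \eqref{depth} shows that $s$ lies to the right of $\Gamma$ for large $L$. The continuations for different $b$ and $L$ agree, since each is obtained along horizontal lines.
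\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Apply Theorem \ref{cont} with $b'\in(b,\gamma_\infty)$ in place of $b$. If $a\ne0$, take $\gamma>b'$, so that the new generators do not affect $d$. Let $\{\lambda_j\}$ be a locally finite $L^{-3}$-net in $\Lambda\cap\{\Re\lambda\ge-2b'\}$, with $\lambda_0=0$. For large $L$, the function
\[
d_0(\omega)=\min\Big\{b,\ \min_j\big((1-2L^{-1})|\Re\lambda_j|+\tfrac L2|\omega-\Im\lambda_j|\big)\Big\}
\]
is at most $d$. Deform \eqref{brom} to the corresponding contour, and split it according to the term which attains the minimum. The part on which $d_0=b$ contributes $O(e^{-b\tau})$. On the $j$th part,
\[
\zeta=\lambda_j+2L^{-1}|\Re\lambda_j|+w,\qquad\Re w=-\tfrac L2|\Im w| .
\]
Here $|e^{w\tau}|\le e^{-c|w||\tau|}$ for $|\arg\tau|\le\vartheta$, once $L>2\tan\vartheta$. The bounds on the $A_j$ follow, since $\hat\Psi$ is integrable on the contour and is $O(|\zeta|^{-1/2})$ at $0$.
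\end{proof}

\section{The Laplace transformed operator}\label{sec:lin}

We now prove Proposition \ref{mainprop}. By complex conjugation we may assume $\omega>0$. For $y\ge R/2$ we have $P(s)=re^{sh}B(s)e^{-sh}r^{-1}$, where
\[
B(s)=\p_r\Delta\p_r-\frac{(r^2+a^2)^2s^2+4Mars\,\p_\varphi+a^2\p_\varphi^2}{\Delta}+\Delta_{S^2}+a^2s^2\sin^2\theta .
\]
On compact parts of the contours, the weight $e^{\omega q}$ for $P(s)$ corresponds to the weight $e^{-\omega\tilde q}$ for $B(s)$. In computing principal symbols we count $\omega$ as a derivative.

\begin{Lemma}\label{ell}
Let $R$ be large, and then $\alpha_0$ small. On both contours $e^{-\omega\tilde q}B(s)e^{\omega\tilde q}$ is elliptic for $y>R$. For $R/2\le y\le3R$, the principal symbol $p$ of $-B(s)$ on $\cC_\pm$ satisfies $\pm\Im p\le0$ near $\{\Re p=0\}$.
\end{Lemma}
\begin{proof}
By symmetry consider $\cC_+$. Write a dot for $d/dy$. Let $\xi$ be dual to $y$, and let $l$ and $m$ be the total and axial angular momenta. Then
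\[
p=\frac\Delta{\dot r^2}(\xi^2-\omega^2\dot H^2)+K,\qquad K=l^2+(M^2+a^2\sin^2\theta)\omega^2-\frac{4Marm\omega+a^2m^2}\Delta .
\]
Here $|K|\sim l^2+\omega^2$. The quantities $K$, $H'$ and $\Delta/r^2$ are real for real $r$, and their arguments are $O(\alpha/y)$.

Let $y\le3R$, where $\tilde q$ is constant. Near $\{\Re p=0\}$ we have $y^2\xi^2+l^2\lesssim y^2\omega^2$. Also $\arg(\Delta/\dot r^2)\le O(\alpha/y)$ and $\Im(\Delta H'^2)\geq\frac32\alpha y^2$. Thus $\Im p\le-\alpha y^2\omega^2$ there, which proves both claims in this region.

Let $y\ge3R$. A zero of the conjugated symbol satisfies
\[
(\omega\dot{\tilde q}+i\xi)^2=n^2+w,\qquad n=-i\omega\dot H,\qquad w=\dot r^2K/\Delta .
\]
Put $\iota=\arctan(y\alpha')\in[0,\alpha/2]$. Up to errors $O(\alpha/y)$, we have $\arg\dot H=\alpha+\iota$ and $\arg w=2\iota$. If $\omega=0$ the equation reads $-\xi^2=w$, which forces $\xi=l=0$.

If $\omega>0$, then $\Re n>0$. Moreover $\Re(w\bar n)>0$, because $0<\arg\dot H-\arg w<\pi$. The function $2(\Re\sqrt z)^2=|z|+\Re z$ is convex, and its gradient at $z=n^2$ is a positive multiple of $n$. Therefore
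\[
\Re\sqrt{n^2+w}>\Re n=\omega\Im\dot H\ge\omega|\dot{\tilde q}|,
\]
and there is no zero.
\end{proof}

Near $x=0$ the two contours join to form a segment of the imaginary axis. There the model operator of \cite{GW1} can be estimated directly.

\begin{Lemma}\label{scri}
There is $x_1>0$ such that, for $|\sigma|\le b$ and $\omega\ge\delta|s|>0$,
\[
\|u\|_{k+2,\omega}+|s|\,\|\p_xu\|_{k,\omega}\lesssim\|P(s)u\|_{k,\omega}.
\]
This holds for every $u$ supported in $|x|<x_1$ and continuous at $x=0$ for which the left side is finite when $k=J=0$.
\end{Lemma}
\begin{proof}
First let $k=J=0$. Conjugate by $e^{s(H-h)}$, whose modulus is comparable to $e^{\omega q}$. Since $\Delta H'=r^2+O(1)$, the operator becomes
\[
P_0=\p_xx^2\p_x+2s\p_x-A,\qquad A=-\Delta_{S^2}+(M^2+a^2\sin^2\theta)\omega^2,
\]
plus two errors. One is $O(x)$ times a second order operator in $V,\Omega,s$. The other is multiplication by $O(|s^2+\omega^2|)=O(|s|)$, and $\|u\|_{L^2}\le2x_1\|\p_xu\|_{L^2}$. Both are absorbed when $x_1$ is small. It suffices to treat $P_0$, with $A$ replaced by one of its eigenvalues $A\ge0$.

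Put $x=i\eta$ and take the Fourier transform in $\eta$. Then $-P_0$ becomes $-\p_\xi\xi^2\p_\xi+A-2s\xi$. On the half-line $\xi=\pm e^z$, this is unitarily equivalent to
\[
-\p_z^2+Q\quad\text{on }L^2(\R),\qquad Q=A+\tfrac14\mp2se^z .
\]
Let $W=A+\frac14+|s|e^z$. Since $\omega\ge\delta|s|$, there is a constant $e$ of modulus one with $\Re e\gtrsim1$ and $\Re(eQ)\gtrsim W$. Let $F=-v''+Qv$. Multiplying by $e\bar v$ gives $\|v'\|+\|W^{1/2}v\|\lesssim\|F\|$. Multiplying by $eW\bar v$, and using $|W'|\le W$, gives
\[
\|W^{1/2}v'\|^2+\|Wv\|^2\lesssim\|F\|\|Wv\|+\|W^{1/2}v'\|\|W^{1/2}v\| .
\]
Thus $\|v''\|+\|W^{1/2}v'\|+\|Wv\|\lesssim\|F\|$. This is the required estimate, because $1+A$ controls $\jap\omega^2$ and two angular derivatives.

The commutators of $P(s)$ with $V$ and $\Omega$ are bounded by the left side of this estimate. The general case follows by induction, using difference quotients along dilations and rotations.
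\end{proof}

We next recall the estimates near the black hole, from \cite[\S\S3--4]{St} and \cite{Va}. Their proofs use the contour only through the ellipticity and the sign in Lemma \ref{ell}. Let $v$ be a function on $\cC_-\times S^2$ vanishing for $y\ge3R$. Let $J=0$, $|\sigma|\le b$, and let $k$ be large.
\begin{enumerate}
\item[(a)] For bounded $s$, $\|v\|_{k+1}\lesssim\|P(s)v\|_k+\|v\|_{L^2}$.
\item[(b)] Let $\omega$ be large. Microlocally away from the null bicharacteristics which are trapped in the past, $v$ is bounded in $\|\cdot\|_{k+1,\omega}$ by $C\|P(s)v\|_{k,\omega}+C\omega^{-1}\|v\|_{k+1,\omega}$. If $I$ is an open interval containing the radii of the trapped set, then
\[
\|v\|_{k+1,\omega}\lesssim\|P(s)v\|_{k,\omega}+\omega^{k+1}\|v\|_{L^2(I\times S^2)} .
\]
\item[(c)] If $\omega$ is large and $|\sigma|\le\gamma<\nu/2$, then $\|v\|_{k+1,\omega}\lesssim\omega\|P(s)v\|_{k,\omega}$.
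\end{enumerate}
Estimate (c) is \cite[Proposition 4.1]{St}. The trapped set enters its proof through \cite[Theorem 4.7]{HV2}, the microlocal form of \cite[Theorem 1]{Dy2}, which holds for every $\gamma<\nu/2$.

Estimates (a) and (b) use only ellipticity, propagation, the radial points at the horizon and hyperbolicity inside it. They therefore hold for systems with principal part $P(s)\,\mathrm{Id}$ and arbitrary first order terms, which affect only how large $k$ must be. This covers $J>0$. Indeed, for $a=0$,
\begin{equation}\label{schw}
P(s)=r\big(\p_r\Delta\p_r-s(2\Delta h'\p_r+(\Delta h')')\big)r^{-1}+\Delta_{S^2}-\kappa^2s^2 .
\end{equation}
The last two terms commute with $V$, so $(V^jv)_{j\le J}$ solves such a system.

Combining (a) with Lemmas \ref{ell} and \ref{scri}, we obtain, for bounded $s$ with $|\sigma|\le b$ and $\omega\ge\delta|s|>0$,
\begin{equation}\label{fred}
[u]_s\lesssim\|P(s)u\|_k+\|u\|_{L^2(|x|\ge x_1/4)} .
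\end{equation}
The last term is compact, so $P(s):X^k\to Y^k$ has closed range and finite dimensional kernel.

\begin{Lemma}\label{inv}
If $\omega>0$ and $s\notin\cQ$, then $P(s):X^k\to Y^k$ is bijective. The operator $P(0)$ is injective on $X_0^k$.
\end{Lemma}
\begin{proof}
Choose $|\vartheta|<\pi/2$ with $\Re(se^{i\vartheta})>0$, and a complex scaling contour of angle $\vartheta$ whose non-real part lies in $D$. If $u\in X^k$ and $P(s)u=0$, then $e^{-sh}u/r$ decays exponentially on this contour. It vanishes since $s\notin\cQ$, and so $u=0$.

For surjectivity it suffices to solve $P(s)u=f$ for a dense set of $f$. The operator $P(s)$ commutes with $\p_\varphi$ and with $\Delta_{S^2}+a^2s^2\sin^2\theta$. The generalised eigenfunctions of the latter are complete in $L^2(S^2)$ by Keldysh's theorem \cite[Chapter V]{GK}, and hence in every Sobolev space. We may thus assume that $f$ takes values in one generalised eigenspace, with fixed azimuthal number. After multiplying by $x/(x+t)$, with $t>0$ small, we may also assume that $f$ is bounded.

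Solve the scaled equation on the contour just chosen. In a Jordan basis it is a triangular system of ordinary differential equations, so the solution $u$ extends to $\overline D\setminus\{0\}$. Each diagonal equation has solutions
\[
y_1=1+O(x),\qquad y_2=e^{2sh}(1+O(x)).
\]
These expansions are differentiable and uniform in $|\arg r|\le\pi/2$ \cite[Chapter 7, \S2]{Ol}. For a bounded source $F$, a particular solution is a constant multiple of
\[
y_1\int_0^xe^{-2sh}y_2F\,dx'-y_2\int_0^xe^{-2sh}y_1F\,dx',
\]
where we integrate along $1/x'=r+e^{i\vartheta}\R_+$. The second term is $O(x^2)$, and this solution and its $x$-derivative are bounded near $0$. Decay on the scaling contour excludes a multiple of $y_2$. Working through the components in turn, we find that $u$ and $\p_xu$ are bounded. By the equation, so is $V^2u$. Lemma \ref{scri} now gives $u\in X^k$.

Finally let $u\in X^k_0$ and $P(0)u=0$. A spherical harmonic component $w$ of $u/r$ satisfies, in Boyer--Lindquist coordinates,
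\[
(\Delta w')'+\big(a^2m^2\Delta^{-1}-\ell(\ell+1)\big)w=0 .
\]
It is $O(r^{-1/2})$, and hence $O(r^{-\ell-1})$. By regularity at the horizon, the constant $\Im(\Delta\bar ww')$ equals $am|w(r_+)|^2$. It vanishes at infinity, so $w=0$ if $am\ne0$. If $am=0$, multiplying by $\bar w$ and integrating gives $w=0$. A sufficiently regular solution is analytic at $r_+$, so $u$ also vanishes for $r<r_+$.
\end{proof}

By \eqref{fred}, Lemma \ref{inv} and the analytic Fredholm theorem, $R(s)$ is meromorphic with poles in $\cQ$. Restriction to the scaling contour is injective and intertwines $R(s)$ with the scaled resolvent. So the pole has order at most one at a simple frequency.

\begin{Lemma}\label{unif}
For $s\in\Upsilon$ and $u\in X^k$ we have $[u]_s\lesssim\jap s\|P(s)u\|_{k,\omega}$.
\end{Lemma}
\begin{proof}
If this fails along a bounded sequence $s_n$, then \eqref{fred} gives a non-zero weak limit in the kernel of $P(s)$, where $s\in\Upsilon\cup\{0\}$. This contradicts Lemma \ref{inv}.

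Let $\omega$ be large and $f=P(s)u$. Apply Lemmas \ref{ell} and \ref{scri} with nested cut-offs. Each commutator gains a factor $\omega^{-1}$, so
\begin{equation}\label{hf1}
\|\chi_\infty u\|_{k+2,\omega}+\|\p_x(\chi_\infty u)\|_{k,\omega}\lesssim\|f\|_{k,\omega}+\omega^{-1}\|u\|_{k+1,\omega}.
\end{equation}
Let $\chi_-$ be a cut-off on $\cC_-$, equal to $1$ for $y\le2R$ and supported in $y<3R$. If $\gamma<\nu/2$, then (c) gives
\begin{equation}\label{hf2}
\|\chi_-u\|_{k+1,\omega}\lesssim\omega\|f\|_{k,\omega}+\|\chi_\infty u\|_{k+2,\omega}.
\end{equation}
If $a=0$, Lemma \ref{photon} gives \eqref{hf2} at any fixed distance from the lattice $\mathbb L$ defined there.

Let $\chi_+$ be a cut-off on $\cC_+$, equal to $1$ for $3R/4\le y\le2R$ and supported in $R/2<y<3R$. In each direction, every null bicharacteristic leaves the support of $\chi_+$ or enters the elliptic region $y>R$. We may therefore apply the semiclassical propagation estimate \cite[Theorem E.47]{DZ} in the direction permitted by the sign of $\Im p$. This gives $\|\chi_+u\|_{k+1,\omega}\lesssim\|P(s)\chi_+u\|_{k,\omega}$.

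The inner part of $[P(s),\chi_+]u$ is supported on the real axis. There $u$ takes the same values on both contours, and the weight on $\cC_+$ is $e^{-2c\omega}$ times that on $\cC_-$. Thus
\begin{equation}\label{hf3}
\|\chi_+u\|_{k+1,\omega}\lesssim\|f\|_{k,\omega}+\|\chi_\infty u\|_{k+1,\omega}+e^{-2c\omega}\|\chi_-u\|_{k+1,\omega}.
\end{equation}
The rest of the real part of $\cC_+$ is controlled by $\chi_-u$ for the same reason. Together, \eqref{hf1}--\eqref{hf3} give the estimate.

When $a=0$ it remains to treat points of $\Upsilon$ close to $\mathbb L$. Such a point lies in a disc of fixed small radius about a lattice point which contains no pole. The estimate holds on the boundary of this disc, if we have used $b+1$ in place of $b$. The norms are uniformly equivalent across the disc, so the maximum principle applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
Lemma \ref{unif} and \eqref{emb} give \eqref{R1}, and also \eqref{R2} for $|s|\ge1$. For $f\in Y^k$, any weak limit of $R(s)f$ as $s\to0$ solves $P(0)u=f$. Hence $P(0):X_0^k\to Y^k$ is bijective, and we let $R(0)$ be its inverse. The operator $x^{-\beta}P(0)x^\beta$ differs from $P(0)$ by $O(\beta)$, so it is bijective for small $\beta>0$.

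Let $f\in E^k$, with $|f|_k=1$, and let $|s|\le1$. Then $u_0=R(0)f$ is bounded in $x^\beta X_0^k$. Put $u_1=x(x+|s|)^{-1}u_0\in X^k$. The function $|s|/(x+|s|)$ and its $V$-derivatives are $O(|s|^\beta|x|^{-\beta})$. It follows that
\[
\|u_1-u_0\|_k+|s|\,\|\p_xu_1\|_k+\|P(s)u_1-f\|_k\lesssim|s|^\beta .
\]
Also
\[
|u_1|_{k+1}\lesssim\sup_x\frac{|x|^{\beta+1/2}}{|x|+|s|}\lesssim|s|^{\beta-1/2}.
\]
By Lemma \ref{unif}, $[R(s)f-u_1]_s\lesssim|s|^\beta$. With \eqref{emb}, this proves \eqref{R2} and \eqref{R3}.
\end{proof}

\section{Connection to black hole perturbation theory}

\subsection{The amplitudes}
Let $\bs$ be as in Theorem \ref{Thm3}, and write $\lambda=\lambda_\bs$. Shrink $\delta$ and choose $b$ so that $|\Re\lambda|+\delta<b<b_*$. Take $L$ large, and put
\[
W_c=\{\Re w\le-c|\Im w|\}.
\]
For $\bt\subset\bs$, let $\Gamma_\bt$ be the part of $\Gamma$ with $|\omega-\Im\lambda_\bt|\le\delta/2L$. By non-resonance, the infimum in \eqref{depth} is attained there at $\lambda_\bt$. So $\Gamma_\bt$ consists of two segments, which meet at $\lambda_\bt+|\Re\lambda_\bt|/L$ and end in $\lambda_\bt+W_{L/2}$. Let $\Psi_\bt$ be its contribution to \eqref{brom}.

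We first show that the potential created by the tail $\Psi_\emptyset$ is integrable in time.

\begin{Lemma}\label{tail}
There is a compactly supported $Y^k$-valued measure $m$ on $W_L$ with
\[
\sum_ppN_p\Psi_\emptyset(\tau)^{p-1}=\int e^{\zeta\tau}dm(\zeta),\qquad\int|\zeta|^{-1}d|m|(\zeta)<\infty .
\]
\end{Lemma}
\begin{proof}
We have $\hat\Psi=R(s)\hat g$, where $g=\cN(\Psi)+f_0\in\cB_d^\rho$. By \eqref{R2}, $|\hat\Psi(\zeta)|_k\lesssim|\zeta|^{(\beta-1)/2}$ near $0$. For $\zeta_i\in W_L$ we have $|\sum\zeta_i|\gtrsim\sum|\zeta_i|$. Hence any convolution $n$ of two or more copies of $\hat\Psi\,d\zeta$ satisfies
\[
\int|\zeta|^{-1-\beta/2}\,d|n|<\infty .
\]
This deals with the terms $p\ge3$.

Now use \eqref{brom} with $2L$ in place of $L$. Up to an entire function, $\hat g(s)=\int(s-\zeta)^{-1}dn(\zeta)$, where $n$ obeys the same bound and is supported in $W_{2L}$ near $0$. Therefore $|\hat g(s)-\hat g(0)|_k\lesssim|s|^{\beta/2}$ on $\Gamma_\emptyset$. By \eqref{R1} and \eqref{R3},
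\[
\|\hat\Psi(\zeta)-R(0)\hat g(0)\|_k\lesssim|\zeta|^{\beta/2}\qquad\text{on }\Gamma_\emptyset .
\]
In the integral of the constant term $R(0)\hat g(0)$, we may replace $\Gamma_\emptyset$ by the chord joining its ends, which avoids $0$. This deals with $p=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
We first localise the equation near $\lambda$. Suppose that $\zeta_1,\dots,\zeta_p\in\Gamma$, with $p\le p_0$, and $\sum\zeta_i\in\Pi_{\delta/8}(\lambda)$. By \eqref{depth} there are $\lambda_i\in\Lambda'$ with
\[
|\Re\lambda_i|+L|\Im(\zeta_i-\lambda_i)|\le|\Re\zeta_i|+O(L^{-1}).
\]
Then $\sum\lambda_i\in\Pi_\delta(\lambda)$. So no new generator occurs, and $\lambda_i=\lambda_{\bt_i}$ with $\sum\bt_i=\bs$. Summing the inequalities gives $L|\Im(\zeta_i-\lambda_i)|<\delta/2$, that is, $\zeta_i\in\Gamma_{\bt_i}$.

Put $v=\cL\Psi_\bs$, and insert \eqref{brom} into $\cN(\Psi)$. By the preceding paragraph, modulo functions holomorphic in $\Pi_{\delta/8}(\lambda)$,
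\begin{equation}\label{local}
\hat\Psi(s)\equiv v(s),\qquad P(s)\hat\Psi(s)\equiv\int v(s-\zeta)\,dm(\zeta)+\Phi(s).
\end{equation}
Here $\Phi$ is the sum of the terms $N_p\cL(\Psi_{\bt_1}\cdots\Psi_{\bt_p})$ with $\sum\bt_i=\bs$ and every $\bt_i\ne\bs$.

The function $\hat\Psi$ is holomorphic in $\Pi_\delta(\lambda_\bt)$ away from the cut issuing from $\lambda_\bt$. For $\bt\neq\emptyset$ we may thus deform $\Gamma_\bt$ to a Hankel contour, made of two segments in $\lambda_\bt+W_{L/2}$ and an arbitrarily small arc around $\lambda_\bt$. In particular, $v$ is holomorphic outside $\lambda+W_{L/2}$ and is $O(|s|^{-1})$ at infinity. Let $S=\C\setminus W_{L/4}$.

We argue by induction on the size of $\bs$, with limits taken in $E^k$. For a non-empty proper $\bt\subset\bs$ we have $\hat\Psi(\lambda_\bt+z)=a_\bt/z+o(|z|^{-1})$. Taking the arc to have radius $|\tau|^{-1}$ shows that $e^{-\lambda_\bt\tau}\Psi_\bt(\tau)\to a_\bt$ as $\tau\to\infty$ in $|\arg\tau|\le\arctan(L/3)$. Also $\Psi_\emptyset\to0$ there. Rotating the ray of integration in $\cL$, we deduce that $z\Phi(\lambda+z)$ tends to the right side of \eqref{rec} as $z\to0$ in $S$. If $\bs$ has one element, then $\Phi=0$.

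Next we bound $v$. For small $t>0$, the quantity
\[
M_t=\sup_{z\in S}|z|\,|v(\lambda+t+z)|_k
\]
is finite. The part of the supremum with $|z|$ bounded below is bounded uniformly in $t$. For $z\in S$ and $\zeta\in W_L$, we have $z-\zeta\in S$ and $|z-\zeta|\gtrsim|z|+|\zeta|$. If $\bs$ has one element, $R(s):Y^k\to E^k$ has at most a simple pole at $\lambda$. Otherwise it is holomorphic at $\lambda$, by non-resonance. In either case \eqref{local} gives, for any $\zeta_0>0$,
\[
M_t\le C_{\zeta_0}+CM_t\int_{|\zeta|<\zeta_0}|\zeta|^{-1}d|m| ,
\]
with $C$ independent of $\zeta_0$ and $t$. By Lemma \ref{tail} we can absorb the last term. Letting $t\to0$ gives $|v(\lambda+z)|_k\lesssim|z|^{-1}$ on $S$.

By dominated convergence, the integral in \eqref{local} has a limit in $Y^k$ as $s\to\lambda$ in $\lambda+S$. Apply $(s-\lambda)R(s)$ to the second relation in \eqref{local}. If $\bs$ has one element, the limit exists and lies in the range of the residue of $R$, and so in the kernel of $P(\lambda)$. Otherwise the limit is $R(\lambda)$ applied to the right side of \eqref{rec}. In both cases $a_\bs\in X^k$, which is the outgoing condition. As $L$ is arbitrarily large, the limit holds in every closed subsector.

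All bounds are locally uniform in $\epsilon$, so $a_\bs$ is holomorphic in $\epsilon$. Its derivative at $\epsilon=0$ is the corresponding limit for $\psi_1$. Finally, for large $L$ the point $\lambda$ belongs to the net used for Theorem \ref{Thm2}, and the Hankel contour argument above gives $A_j\to a_\bs$.
\end{proof}

\subsection{Recovering the frequencies}
The frequencies can be read off from the solution on the real time axis, for instance from the radiation field, without knowing the tail.

\begin{Corollary}\label{moments}
Let $\bs$ be as in Theorem \ref{Thm3}, and let $\Re s_0>0$. Suppose that the closed disc with centre $s_0$ and radius $|s_0-\lambda_\bs|$ lies in $\{\Re s>-b_*\}$ and meets $\cS$ only at $\lambda_\bs$. Put
\[
m_n=\frac1{n!}\int_0^\infty\tau^ne^{-s_0\tau}\psi(\tau)\,d\tau .
\]
Then $(s_0-\lambda_\bs)^{n+1}m_n\to a_\bs$. At any point of $\Sigma$ where $a_\bs\ne0$, we therefore have $\lambda_\bs=s_0-\lim m_n/m_{n+1}$.
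\end{Corollary}
\begin{proof}
The numbers $(-1)^nm_n$ are the Taylor coefficients of $\hat\psi$ at $s_0$. The cut from $\lambda_\bs$ leaves the disc transversally, and $\hat\psi(s)-a_\bs/(s-\lambda_\bs)=o(|s-\lambda_\bs|^{-1})$ in sectors avoiding the cut. By the transfer theorem of \cite{FO}, the Taylor coefficients of this difference are $o(|s_0-\lambda_\bs|^{-n})$.
\end{proof}

\appendix
\section{An estimate at the photon sphere}

Let $a=0$, so that $\kappa=3\sqrt3M$. Let $\mathbb L$ be the lattice of \cite{SZ}, consisting of the points $\kappa^{-1}\big(-(n+\frac12)\pm i(\ell+\frac12)\big)$ with integers $n,\ell\ge0$.

\begin{Lemma}\label{photon}
Fix $b,\delta>0$ and $J\ge\kappa b+2$, and let $k$ be large. Suppose that $|\sigma|\le b$, that $\omega$ is large, and that $\operatorname{dist}(s,\mathbb L)\ge\delta$. Then every $v$ on $\cC_-\times S^2$ vanishing for $y\ge3R$ satisfies $\|v\|_{k+1,\omega}\lesssim\|P(s)v\|_{k,\omega}$.
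\end{Lemma}
\begin{proof}
If not, there is a sequence with $\omega\to\infty$ and $\sigma\to\sigma_\infty$, each $v$ consisting of a single spherical harmonic, such that
\[
\|v\|_{k+1,\omega}=\omega^{k+1},\qquad\|P(s)v\|_{k,\omega}=o(\omega^{k+1}).
\]
Near $r=3M$ let $z=\int_{3M}^r\Delta^{-1/2}dr$, and let $u$ be the radial part of $\Delta^{1/4}v/r$. By \eqref{schw},
\begin{equation}\label{ode}
u''-s(2h_zu'+h_{zz}u)-\mu u+q_1u=F,\qquad\mu=\ell(\ell+1)+\kappa^2s^2 .
\end{equation}
Here $q_1$ is a fixed smooth function, $h_z(0)=0$ and $h_{zz}(0)=\kappa$.

Let $I\Subset I'$ be small intervals about $0$. Then $u$ is bounded in $H^J(I')$, and $\omega^{-1}F\to0$ in $H^J(I')$. On the bicharacteristics trapped in the past, $l^2=\kappa^2\omega^2$ and the momentum dual to $z$ vanishes. This is the reason for our choice of $h$. The first part of (b), applied to $(V^jv)_{j\le J}$, therefore gives $\omega^{-1}u\to0$ in $H^{J+1}(I')$.

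Let $\chi\ge0$ be supported in $I'$, with $\chi=1$ on $I$ and $z\chi'\le0$. Differentiate \eqref{ode} $J$ times, multiply by $\omega^{-1}\chi\overline{u^{(J)}}$, integrate and take the imaginary part. Since $\Im\mu=2\kappa^2\sigma\omega$, we obtain
\[
\int\big((2Jh_{zz}+2\kappa^2\sigma)\chi-\chi'h_z\big)|u^{(J)}|^2dz\le C\|u\|_{H^{J-1}(I')}+o(1).
\]
The left side controls $\|u^{(J)}\|^2_{L^2(I)}$. Pass to a subsequence with $u\to u_\infty\in H^J(I')$ in $H^{J-1}(I')$. If $u_\infty=0$, then $u\to0$ in $H^J(I)$, contradicting the second part of (b). So $u_\infty\ne0$.

Dividing \eqref{ode} by $s$ now shows that $\mu/s$ is bounded. We may assume that $\mu/s\to\mu_\infty$, and then
\[
2h_zu_\infty'+(h_{zz}+\mu_\infty)u_\infty=0 .
\]
The imaginary part of $\mu/s$ gives $\ell(\ell+1)/|s|^2\to\kappa^2$. The real part then gives $\Re\mu_\infty=2\kappa^2\sigma_\infty$. On each side of $0$, $u_\infty$ is a multiple of $|z|^n$ times a smooth non-vanishing function, where $n=-\frac12-\mu_\infty/2\kappa$. Since $\Re n\le\kappa b-\frac12$ and $u_\infty\in H^J$, the number $n$ is a non-negative integer. Thus $\mu+(2n+1)\kappa s=o(\omega)$, that is,
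\[
(\kappa s+n+\tfrac12)^2+(\ell+\tfrac12)^2=o(\omega).
\]
Hence $\operatorname{dist}(s,\mathbb L)\to0$, a contradiction.
\end{proof}

Together with ellipticity on the scaled end, the lemma shows that the points of $\cQ$ in a vertical strip approach $\mathbb L$, in agreement with \cite{SZ}. Modulo $(2\kappa)^{-1}\mathbb Z$, their imaginary parts form a sequence tending to zero. A point of $\Lambda$ with $\Re\lambda\ge-b$ is a sum of at most $b/\gamma_1$ of them. The imaginary parts of such points therefore lie in a closed countable set, as stated after Theorem \ref{Thm1}.

\end{document}
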